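# Irreducibility of spaces of maps with an attracting cycle.

Claude

*Autonomous unpublished manuscript*

> **Abstract.** Let $\mathrm{Per}_n(\lambda)$ be the set of maps of degree $d$ having a cycle of period $n$ with multiplier $\lambda$. We show that this hypersurface is irreducible for every $n$ and every $|\lambda|<1$, both for polynomials of degree $d\ge3$ and for rational maps of degree $d\ge 2$. One case is left undecided, that of quadratic rational maps with $\lambda=0$. For $\lambda\ne0$ the proof uses surgery in the attracting basin to compare a given multiplier with a generic one. For $\lambda=0$ it extends to all higher degrees the theorem of Arfeux and Kiwi on cubic polynomials.

## §1. Introduction.

We begin with some notation. Throughout, $X$ is either the space $\mathrm{Rat}_d$ of all rational maps of degree $d\ge2$, or the space $\mathrm{Poly}_d$ of all polynomials of degree $d\ge3$. The group $G$ of Möbius transformations, or of affine transformations respectively, acts on $X$ by conjugation. The word *period* means least period, and for a polynomial only finite periodic points are counted. The *multiplier* of a point $x$ of period $n$ is the derivative of $f^{\circ n}$ at $x$. Put

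$$\mathrm{Per}_n(\lambda)=\{f\in X: f \text{ has a point of period } n \text{ with multiplier }\lambda\}.$$

If $\lambda\ne1$, such a cycle cannot collapse to one of lower period in a limit, and $\mathrm{Per}_n(\lambda)$ is an algebraic hypersurface in $X$. Since $G$ is connected, this hypersurface is irreducible if and only if its image in the moduli space $X/G$ is irreducible.

> **Main Theorem.** *If $n\ge1$ and $|\lambda|<1$, then $\mathrm{Per}_n(\lambda)$ is irreducible, except possibly when $X=\mathrm{Rat}_2$ and $\lambda=0$.*

**Remarks.** These loci, and the question of their irreducibility, go back to Milnor's work on quadratic rational maps and cubic polynomials [M2], [M3]. Arfeux and Kiwi [AK] proved irreducibility for cubic polynomials with $\lambda=0$, and their theorem is used below when $d=3$ and $\lambda=0$. Buff, Epstein and Koch [BEK] treated the related curves on which a critical point eventually maps to a fixed point. For quadratic rational maps with $\lambda=0$, Ramadas [R] showed that irreducibility would follow from that of the Gleason polynomials over $\mathbf Q$. I know of no earlier result valid for all periods when $\lambda\neq0$, or when $d\ge4$.

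The starting point is the method of [M1]. There a hyperbolic component is identified with a space of Blaschke products, by changing the dynamics inside the attracting basins through quasiconformal surgery. We will change the dynamics in a single basin, with no hypothesis on the other critical orbits. The surgery can then no longer be expected to depend continuously on the map. However, it does respect connected components, and that is all we need.

Section 2 introduces the space of maps with a marked periodic point, and shows that the generic fiber of its multiplier function is connected. Section 3 uses surgery to carry this conclusion to every fiber with $0<|\lambda|<1$. Many repelling and indifferent multipliers are then reached by Galois conjugation. Sections 4 and 5 deal with $\lambda=0$ by marking the periodic critical point. Section 4 reduces the problem to polynomials, and Section 5 solves it in degree four or more.

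**Remark.** Nothing here decides whether $\mathrm{Per}_n(0)$ is irreducible for quadratic rational maps. The surgery stops short of $\lambda=0$ (compare 2.2), and the argument of §5 needs a parameter space of dimension at least three.

Several other ideas are borrowed. Douady and Hubbard [DH] observed that a limit of surgeries is quasiconformally conjugate to the surgery of the limit. Bassanelli and Berteloot [BB] studied the motion of the quadratic curves $\mathrm{Per}_n(\lambda)$ as $\lambda$ varies in the unit disk. The quadratic degeneration in 2.4 is the one analyzed by Epstein [E], and the degeneration in §4 is an anti-integrable limit in the sense of [AA]. The reduction from rational maps to polynomials follows [R]. The plan of changing an itinerary until it is constant comes from [AK], and loops which change itineraries appear already in [BDK].

## §2. The Space of Marked Periodic Points.

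The case $n=1$ is elementary: once the fixed point is placed at the origin, all conditions are linear in the coefficients. So assume from now on that $n\ge2$.

**Definition 2.1.** Let $Y$ be the quasi-projective variety of all pairs $(f,x)$, where $f\in X$ and $x$ has period $n$ under $f$. Let $\Lambda:Y\to\mathbf C$ be the multiplier function. We write

$$Y(\lambda)=\Lambda^{-1}(\lambda),\qquad Y^*=Y\smallsetminus Y(1).$$

Thus $\mathrm{Per}_n(\lambda)$ is the image of $Y(\lambda)$ in $X$. By the implicit function theorem, $Y^*$ is smooth and the projection $Y^*\to X$ is a local biholomorphism.

**Example 2.2.** A quadratic rational map with a marked point of period two can be put in the form

$$z\mapsto \frac{1+\alpha z}{z^2+\beta z},\qquad \alpha\beta\ne1,$$

with marked point $0$. The multiplier is $\alpha\beta$. The fibers with $\lambda\ne0$ are connected and smooth, while the fiber over $0$ breaks into two lines.

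> **Lemma 2.3.** *The manifold $Y^*$ is connected, hence irreducible.*

**Proof.** Let $X'\subset X$ be the Zariski open set on which $f^{\circ n}$ has only simple fixed points. The part of $Y^*$ over $X'$ is dense in $Y^*$, and is a finite covering of the connected manifold $X'$. All but finitely many of the maps $z^d+c$ belong to $X'$. It is known that the curve of pairs $(c,z)$, with $z$ of period $n$ under $z^d+c$, is irreducible for all $d\ge 2$ and all $n$. (See [Bo] for $d=2$, and [LS] or [GO] in general.) So the covering is connected over this one line, and therefore it is connected. □

> **Lemma 2.4.** *Over every compact set $K\subset\mathbf C\smallsetminus\{1\}$, the map $\Lambda:Y^*\to\mathbf C$ has a continuous section.*

**Proof.** First suppose that $d\ge3$. Let $g(z)=z^{d-1}(z-1)$, and consider the polynomial

$$f(z)=x_1+sz+g(z)/\varepsilon,\qquad s=t\,\varepsilon^{n-1}.$$

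It maps $0\mapsto x_1\mapsto\cdots\mapsto x_{n-1}\mapsto x_n=0$ precisely when

$$g(x_j)=\varepsilon\,(x_{j+1}-x_1-sx_j),\qquad 1\le j\le n-1 .$$

For $\varepsilon=0$ these equations have the solution $x_1=\cdots=x_{n-1}=1$, with Jacobian matrix the identity. Hence, for $t$ in any given disk and $\varepsilon$ small, there is a nearby solution depending holomorphically on $(t,\varepsilon)$. If $\varepsilon\ne0$, the origin then has period $n$, with multiplier

$$t\prod_{j=1}^{n-1}\bigl(g'(x_j)+\varepsilon s\bigr).$$

This function of $t$ tends locally uniformly to the identity as $\varepsilon\to0$. For small $\varepsilon$ it therefore has an inverse branch defined on $K$, which gives the section.

Now suppose that $d=2$. Let $\omega=e^{2\pi i/n}$, and take $a\ne\omega$ close to $\omega$. Put $L(z)=az+1$ and

$$\delta=L^{\circ n}(0)=1+a+\cdots+a^{n-1}.$$

Then $\delta$ is small and non-zero, while the points $L^{\circ j}(0)$ with $0<j<n$ stay away from the origin. Consider the quadratic map $f(z)=L(z)+\delta^2s/z$. For $s$ and $w$ in compact subsets of $\mathbf C\smallsetminus\{0\}$ we have

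$$f(\delta w)=1+\delta\,(aw+s/w),$$

and $f=L+O(\delta^2)$ along the next $n-1$ steps of the orbit. It follows that

$$\frac{f^{\circ n}(\delta w)}{\delta}\;\longrightarrow\; w+1+\frac{s}{\omega w}\qquad\text{as } a\to\omega,$$

locally uniformly in $(s,w)$. The limit map has a simple fixed point $w=-s/\omega$, with multiplier $1-\omega/s$. So $f$ has a point of period $n$, depending holomorphically on $s$, whose multiplier tends to $1-\omega/s$. This last function maps $\mathbf C\smallsetminus\{0\}$ biholomorphically onto $\mathbf C\smallsetminus\{1\}$, and we conclude as before. □

> **Corollary 2.5.** *For all but finitely many $\lambda$, the fiber $Y(\lambda)$ is smooth and connected.*

**Proof.** Any morphism of complex algebraic varieties is a locally trivial topological fibration over some dense Zariski open subset of its target [V, Corollaire 5.1]. So there is a finite set $E$, containing $1$ and all critical values of $\Lambda$ on $Y^*$, such that $\Lambda$ is a fibration over $\mathbf C\smallsetminus E$. The total space of this fibration is connected by 2.3. Hence $\pi_1(\mathbf C\smallsetminus E)$ acts transitively on the set of components of a fiber.

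Apply 2.4 to a compact deformation retract of $\mathbf C\smallsetminus E$. The component which meets the section is fixed by this action, so it is the only component. □

## §3. Attracting Fibers are Connected.

We now remove the exceptional values of 2.5 from the punctured unit disk.

> **Theorem 3.1.** *For $0<|\lambda|<1$, the variety $Y(\lambda)$ is smooth and connected. In particular, $Y(\lambda)$ and $\mathrm{Per}_n(\lambda)$ are irreducible.*

Let $(f,x)\in Y(\lambda)$, and let $\Omega$ be the full basin of the cycle of $x$. Choose a root $\lambda^{1/n}$. The Kœnigs coordinate at $x$ extends to a holomorphic function $\kappa:\Omega\to\mathbf C$ with $\kappa\circ f=\lambda^{1/n}\kappa$. Define a Beltrami differential $\nu_f$ by

$$\nu_f=\kappa^*\!\left(\frac{\zeta}{\bar\zeta}\,\frac{d\bar\zeta}{d\zeta}\right)\ \text{ on }\Omega,\qquad \nu_f=0\ \text{ elsewhere}.$$

It is $f$-invariant, and does not depend on the choice of $\kappa$ or of the root.

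For $\operatorname{Re}s>0$, let $\phi$ be the quasiconformal homeomorphism of the sphere which fixes $0,1,\infty$ and has Beltrami differential $\frac{s-1}{s+1}\,\nu_f$. (See [AB].) Put

$$T_s(f,x)=\bigl(\phi\circ f\circ\phi^{-1},\ \phi(x)\bigr).$$

This is again a point of $Y$. It depends holomorphically on $s$, and equals $(f,x)$ when $s=1$.

> **Lemma 3.2.** *The transformation $T_s$ maps $Y(\lambda)$ bijectively onto $Y(\lambda_s)$, where $\lambda_s=\lambda|\lambda|^{s-1}$. Furthermore, $Y(\lambda)$ is smooth.*

**Proof.** The homeomorphism $\ell_s(\zeta)=\zeta|\zeta|^{s-1}$ has Beltrami coefficient $\frac{s-1}{s+1}\,\zeta/\bar\zeta$, and satisfies $\ell_s(\lambda\zeta)=\lambda_s\ell_s(\zeta)$. Hence $\ell_s\circ\kappa\circ\phi^{-1}$ is holomorphic. It is a Kœnigs function for the new map, whose multiplier is therefore $\lambda_s$.

The inverse of $\ell_s$ is $\ell_{s'}$, where $s'=(1-i\operatorname{Im}s)/\operatorname{Re}s$. If we apply $T_s$ and $T_{s'}$ in succession, in either order, the composite conjugacy has zero dilatation almost everywhere and fixes $0,1,\infty$. So it is the identity, and $T_s$ is bijective.

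Finally, the derivative of $\lambda_s$ at $s=1$ is $\lambda\log|\lambda|\neq0$. Thus $d\Lambda\ne0$ at every point of $Y(\lambda)$. □

**Caution.** We do not claim that $T_s$ is continuous. The basin of a nearby map may occupy a definite area outside $\Omega$, so $\nu_f$ need not vary continuously in measure. The following weaker statement replaces the covering property used in [M1, §4].

> **Lemma 3.3.** *The connected component of $Y(\lambda_s)$ which contains $T_s(f,x)$ is a locally constant function of $(f,x)\in Y(\lambda)$.*

**Proof.** Let $(f_k,x_k)\to(f,x)$ in $Y(\lambda)$. It is enough to show that, along some subsequence, $T_s(f_k,x_k)$ lies in the component of $T_s(f,x)$.

The conjugacies $\phi_k$ which define $T_s(f_k,x_k)$ are normalized and uniformly quasiconformal. Pass to a subsequence on which they converge uniformly to a quasiconformal homeomorphism $\phi_\infty$. Then $T_s(f_k,x_k)$ converges to

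$$(g,y)=\bigl(\phi_\infty\circ f\circ\phi_\infty^{-1},\ \phi_\infty(x)\bigr).$$

The point $y$ has period $n$, and by continuity its multiplier is $\lambda_s$. Since the components of the manifold $Y(\lambda_s)$ are open, it remains to join $(g,y)$ to $T_s(f,x)$ by a path in $Y(\lambda_s)$.

Every compact subset of $\Omega$ lies in the basin of the marked cycle of $f_k$ for large $k$. The Kœnigs functions, suitably normalized, converge there. Hence $\nu_{f_k}\to\nu_f$ almost everywhere on $\Omega$. By the convergence theorem for Beltrami coefficients [LV], the maps $\phi_\infty$ and $\phi$ have the same Beltrami differential on $\Omega$.

Thus $\psi=\phi_\infty\circ\phi^{-1}$ is a quasiconformal conjugacy from $T_s(f,x)$ to $(g,y)$ which is conformal on the basin of the marked cycle. Its Beltrami differential $\mu$ is invariant, and vanishes on that basin. Integrating $\tau\mu$ for $0\le\tau\le1$, with the same normalization, we obtain a path from $T_s(f,x)$ to $(g,y)$ along which the multiplier is constant. □

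**Proof of 3.1.** By 2.5, we can choose $\lambda$ in the punctured disk so that $Y(\lambda)$ is connected. As $s$ ranges over the right half-plane, $\lambda_s$ takes every value in the punctured disk. By 3.3, the image $T_s(Y(\lambda))$ lies in a single component of $Y(\lambda_s)$. By 3.2, this image is the whole of $Y(\lambda_s)$. □

> **Corollary 3.4.** *The hypersurface $\mathrm{Per}_n(\lambda)$ is irreducible whenever $\lambda$ is transcendental, or is a non-zero algebraic number with some Galois conjugate in the open unit disk.*

**Proof.** Some field automorphism of $\mathbf C$ carries $\lambda$ to a point $\lambda'$ of the punctured disk. Since $Y$ and $\Lambda$ are defined over $\mathbf Q$, it induces a homeomorphism from $Y(\lambda)$ to $Y(\lambda')$ in the Zariski topology. □

## §4. Maps with a Marked Periodic Critical Point.

The next two sections are devoted to the following result, which completes the proof of the Main Theorem.

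> **Theorem 4.1.** *Let $d\ge3$. The variety of pairs $(f,c)$, where $f\in X$ and $c$ is a critical point of period $n$, is irreducible. Hence $\mathrm{Per}_n(0)$ is irreducible.*

Conjugating by an element of $G$, we can place $c$ at the origin and a fixed point at infinity. So it suffices to prove irreducibility for the set $U\subset X$ of maps which fix $\infty$ and have $0$ as a critical point of period $n$.

Among maps for which $0$ is critical and $f^{\circ n}(0)=0$, *the period of $0$ is locally constant.* Indeed, if this period is $m$ for one map, then for all nearby maps the orbit of $0$ converges to an attracting cycle of period $m$.

Every $f\in U$ can be written uniquely as

$$f=x_1+g/h .$$

Here $x_1=f(0)$, the polynomial $g$ is monic of degree $d$ and divisible by $z^2$, and $h$ is a polynomial of degree at most $d-1$ which is prime to $g$. The map $f$ is a polynomial exactly when $h$ is a constant $\varepsilon$. The points $x_j=f^{\circ j}(0)$ satisfy

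$$g(x_j)=h(x_j)\,(x_{j+1}-x_1),\qquad 1\le j\le n-1,\qquad x_n=0. \tag{1}$$

We will study these equations also when $h$ is not prime to $g$, and particularly when $h=0$.

Let $a$ be the coefficient of $z^{d-1}$ in $h$. The terms of top degree in (1) give the system

$$x_j^{d-1}\bigl(x_j-a(x_{j+1}-x_1)\bigr)=0 .$$

The non-zero coordinates of a solution satisfy a square linear system, whose determinant is a polynomial in $a$ equal to $1$ at $a=0$. Hence there is a finite set $T$, not containing $0$, such that for $a\notin T$ the only solution is $x=0$.

**Definition 4.2.** Let $B$ be the space of all pairs $(g,h)$ of the above form with $a\notin T$, where $h$ need not be prime to $g$. A *slice* is a non-empty intersection of $B$ with an affine subspace. For a slice $S$, let $W(S)\subset S\times\mathbf C^{n-1}$ be the set of solutions of (1). The *polynomial slice* $P$ consists of all pairs in which $h=\varepsilon$ is constant, possibly zero.

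> **Lemma 4.3.** *The projection $W(S)\to S$ is proper, with finite fibers. Every irreducible component $Z$ of $W(S)$ has the same dimension as $S$, and projects onto $S$. If $S'\subset S$ is a smaller slice, then the part of $Z$ over $S'$ is a non-empty union of irreducible components of $W(S')$.*

**Proof.** If there were unbounded solutions over a compact subset of $S$, then after rescaling they would accumulate on a non-zero solution of the top degree system. So the projection is proper. Its fibers are compact algebraic subsets of $\mathbf C^{n-1}$, hence finite.

There are $n-1$ equations in (1), so $\dim Z\ge\dim S$. By finiteness equality holds, and by properness the image of $Z$ is all of $S$. The part of $Z$ over $S'$ is cut out by $\dim S-\dim S'$ further equations. Each of its components therefore has dimension at least $\dim S'$, and so is a component of $W(S')$. □

A solution of (1) with $h$ prime to $g$ defines a map $f=x_1+g/h$ of degree $d$, with $f^{\circ j}(0)=x_j$. If $S$ contains a coprime pair, then such solutions form a dense connected subset of each component $Z$ of $W(S)$. The period of $0$ is constant on this subset. We call it the *period of $Z$*.

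There is a distinguished solution $p_0$, given by

$$g(z)=z^{d-1}(z-1),\qquad h=0,\qquad x_1=\cdots=x_{n-1}=1 .$$

At $p_0$ the Jacobian matrix of (1) with respect to $x$ is the identity. So $W(P)$ and $W(B)$ are smooth at $p_0$, and each has exactly one component through this point. That component has period $n$, since $x_1,\dots,x_{n-1}$ are non-zero near $p_0$.

> **Lemma 4.4.** *For $d\ge3$, every component of $W(P)$ of period $n$ contains $p_0$. Equivalently, there is only one such component.*

For $d=3$ this follows from the theorem of Arfeux and Kiwi [AK]: *in the moduli space of cubic polynomials with a marked critical point, the curve on which that point has period $n$ is irreducible.* Indeed, this curve is the quotient of the polynomial set $U$ by the connected group of conjugations $z\mapsto\rho z$. For $d\ge4$, the proof will be given in §5.

**Proof of 4.1.** If $X=\mathrm{Poly}_d$, then $U$ is a dense open subset of the unique component of $W(P)$ of period $n$, and we are done.

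If $X=\mathrm{Rat}_d$, then $U$ is a closed hypersurface in the space of triples $(x_1,g,h)$ with $h$ prime to $g$. No component of $U$ can lie in a hyperplane $a=\text{constant}$. For it would then fill that hyperplane, and so would contain maps with $x_1=0$, for which the origin is fixed. Thus the part of $U$ with $a\notin T$ is dense in $U$. It is also a dense open subset of the union of the components of $W(B)$ of period $n$.

By 4.3, each of these components contains a component of $W(P)$, again of period $n$. By 4.4 it contains $p_0$. Hence there is only one. □

## §5. Polynomials of Degree Four or More.

Let $d\ge4$ and $e=d-2$. Fix a component $Z$ of $W(P)$ of period $n$. Let $\Sigma$ be the part of $Z$ over the two-dimensional slice

$$g(z)=z^e(z-A)(z-1),\qquad h=\varepsilon,\qquad (A,\varepsilon)\in\mathbf C^2 .$$

By 4.3, $\Sigma$ has pure dimension two. Its points satisfy

$$x_j^e(x_j-A)(x_j-1)=\varepsilon\,(x_{j+1}-x_1),\qquad 1\le j\le n-1. \tag{2}$$

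When $\varepsilon\ne0$, the points $x_1,\dots,x_n$ are distinct.

When $\varepsilon=0$, each $x_j$ is equal to $0$, $A$ or $1$. To every word $w=w_1\cdots w_{n-1}$ in the three letters $0,A,1$, associate the line $L_w$ on which $\varepsilon=0$ and $x_j=w_j$, with $A$ as parameter. We say that $w$ *occurs* if $L_w\subset\Sigma$. By 4.3, the set $\Sigma\cap\{\varepsilon=0\}$ is non-empty, and is the union of the lines $L_w$ for which $w$ occurs.

The point $p_0$ lies on the line of the word $11\cdots1$. We will show that this word occurs by using three kinds of moves.

> **Lemma 5.1.** *If $w$ occurs, then so does the word obtained by interchanging the letters $A$ and $1$ throughout.*

**Proof.** The multiplicative group acts on $W(P)$ by

$$(g,\ \varepsilon,\ x)\mapsto\bigl(\rho^{-d}g(\rho z),\ \rho^{1-d}\varepsilon,\ x/\rho\bigr).$$

Being connected, it preserves $Z$. For a point of $L_w$ with $A\ne0$, take $\rho=A$. The roots $A$ and $1$ are carried to $1$ and $1/A$ respectively, so we obtain the point with parameter $1/A$ on the line of the new word. □

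> **Lemma 5.2.** *If $w$ occurs and $w_j=0$, then some word $w'$ occurs which has $w'_j=A$, and has the letter $1$ in the same places as $w$.*

**Proof.** Let $p$ be the point of $L_w$ with $A=0$. The function $x_j-A$ vanishes at $p$. Since $\Sigma$ has pure dimension two, the zero set of this function on $\Sigma$ contains a curve through $p$.

On the other hand, $x_j-A$ has no zero on $\Sigma$ with $\varepsilon\ne0$, since by (2) such a zero would force $x_{j+1}=x_1$. So the curve is one of the lines $L_{w'}$, and $w'_j=A$. Since this line passes through $p$, the words $w$ and $w'$ have the letter $1$ in the same places. □

> **Lemma 5.3.** *Suppose that $w$ occurs, with $w_j=A$ and with $w_i=1$ for all $i>j$. Then some word $w'$ occurs with $w'_i=1$ for all $i\ge j$.*

**Proof.** We bring the roots $A$ and $1$ close together, and then follow a loop which moves $x_j$ from one of them to the other without disturbing the later points.

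*Coordinates.* Write

$$A=1+2\alpha,\qquad c=1+\alpha,\qquad y_i=c-x_i,\qquad \varepsilon=-\eta .$$

Thus the letter $1$ corresponds to $y_i=\alpha$, and the letter $A$ to $y_i=-\alpha$. Note that $y_n=c$. Choose $\alpha_0>0$ so small that, whenever $|\alpha|\le2\alpha_0$, we have

$$|A-1|<\tfrac18,\qquad \tfrac12<|c^{-e}|<2,\qquad |\arg c^{-e}|<\pi/24,\qquad |\arg c|<\pi/24.$$

Over this disk we will use the holomorphic function

$$t=\alpha^2+\eta\,c^{-e}(x_1-c).$$

From now on $\eta$ is real, positive and small, and all estimates are uniform as $\eta\to0$. By 4.3 the $x_i$ are bounded. So by (2), each of them lies within distance $1/4$ of $0$ or of $1$.

Let $\Gamma_\eta$ be the curve consisting of the points of $\Sigma$ with $\varepsilon=-\eta$ for which

$$|\alpha|<2\alpha_0,\qquad |t|<2\alpha_0^2,\qquad |x_i-1|<1/2\quad (j\le i\le n-1).$$

The last condition is both open and closed, and $t=\alpha^2+O(\eta)$. Hence $t$ maps $\Gamma_\eta$ properly to the disk $|t|<2\alpha_0^2$. After normalizing $\Gamma_\eta$, this map is a branched covering, so paths in the disk can be lifted.

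On $\Gamma_\eta$, equation (2) reads

$$y_i^2-\alpha^2=\eta\,(x_1-c+y_{i+1})\,x_i^{-e},$$

and $x_i^{-e}=c^{-e}+O(|y_i|)$ for $j\le i\le n-1$. Setting $u_i=y_i/\eta$ and $\tau=t/\eta^2$, we obtain

$$u_i^2=\xi_i+O(|u_i|),\qquad\text{where}\quad \xi_i=\tau+c^{-e}u_{i+1},\qquad j\le i\le n-1. \tag{3}$$

In particular, $u_i^2=\xi_i\,(1+o(1))$ wherever $\xi_i$ tends to infinity.

*The loop.* Let $q$ be the point of $L_w$ with $\alpha=\alpha_0$. It is isolated in its fiber under the map $(t,\varepsilon):\Sigma\to\mathbf C^2$. Since $\Sigma$ has pure dimension two, this map is open at $q$. Hence there are points $q_\eta\in\Gamma_\eta$ with $t=\alpha_0^2$ which converge to $q$ as $\eta\to0$. At $q_\eta$, the number $y_j$ is close to $-\alpha_0$, and $y_i$ is close to $\alpha_0$ for $j<i<n$.

Put $m=n-1-j$ and $\gamma=\frac32\cdot2^{-m}$, so that

$$2^{-m}<\gamma<2^{1-m}\le 2 .$$

Let $\tau$ decrease along the real axis from $\alpha_0^2/\eta^2$ to $\eta^{-\gamma}$, then travel once around the circle $|\tau|=\eta^{-\gamma}$, and then return along the real axis. Lift this loop to a path in $\Gamma_\eta$ starting at $q_\eta$.

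*The later points.* We claim that there is a constant $C$ such that, for $j<i\le n$,

$$|\arg u_i|<\pi/6\quad\text{and}\quad |u_i|\ge C^{-1}\eta^{-2^{i-n}}\qquad\text{along the whole path}, \tag{4}$$

$$|u_i|\le C\,\eta^{-2^{i-n}}\qquad\text{along the circular part}. \tag{5}$$

This is clear for $u_n=c/\eta$. Suppose that it holds for $i+1$, where $j<i<n$. Then $|\arg(c^{-e}u_{i+1})|<\pi/4$.

On the two real segments $\tau$ is positive, so $|\arg\xi_i|<\pi/4$ and $|\xi_i|\ge|c^{-e}u_{i+1}|$. On the circle we have $\tau=o(|u_{i+1}|)$, because $\gamma<2^{1-m}\le2^{i+1-n}$. So there $\xi_i=c^{-e}u_{i+1}(1+o(1))$.

In both cases (3) gives $u_i^2=\xi_i(1+o(1))$. The bounds on $|u_i|$ follow, after enlarging $C$, and so does the inequality $|\arg u_i^2|<\pi/3$. Since $u_i$ is continuous and starts near the positive axis, we get $|\arg u_i|<\pi/6$. This proves (4) and (5) by descending induction.

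*The point $x_j$.* On the two real segments, (4) shows that $|\arg\xi_j|<\pi/4$ and $|\xi_j|\ge\eta^{-\gamma}$. So along each segment, $u_j$ stays within an angle $\pi/6$ of one half of the real axis.

On the circle, (5) gives $u_{j+1}=O(\eta^{-2^{-m}})=o(|\tau|)$. Hence $u_j^2=\tau(1+o(1))$, and $u_j$ passes from one half-axis to the other. It started near the negative half-axis, so it ends near the positive one.

*Conclusion.* At the end of the path $t=\alpha_0^2$. Therefore $\alpha^2=\alpha_0^2+O(\eta)$, and $y_i^2=\alpha_0^2+O(\eta)$ for $j\le i\le n-1$. All of these $y_i$ have positive real part. Letting $\eta\to0$ along a subsequence, we obtain a point of $\Sigma$ with

$$\varepsilon=0,\qquad \alpha=\pm\alpha_0,\qquad y_j=\cdots=y_{n-1}=\alpha_0 .$$

This point lies on the line of some word which occurs. The letters of that word in places $j,\dots,n-1$ are all $1$ if $\alpha=\alpha_0$, and are all $A$ if $\alpha=-\alpha_0$. In the second case, apply 5.1. □

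**Proof of 4.4 for $d\ge4$.** Among the words which occur, choose one whose final string of $1$'s is as long as possible. Suppose that this string is preceded by a letter $w_j\ne1$. By 5.2 we may assume that $w_j=A$, and then 5.3 produces a longer final string. This contradiction shows that the word $11\cdots1$ occurs. Hence $p_0\in Z$. This completes the proof of 4.4, and with it the proofs of 4.1 and of the Main Theorem. □
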